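# Fisher–KPP fronts in a space-time random environment: logarithmic delay and convergence to a travelling wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Fisher–KPP equation on $\mathbb R^d$, $d\ge3$, with a multiplicative Gaussian noise that is white in time and correlated in space. It was predicted in 2001 that weak noise does not roughen its fronts. We prove this throughout the $L^2$ region, in the strong form of Bramson's theorem. A planar front is located at $vt-\frac{3}{2v}\log t$, a front issued from compactly supported data is located at $vt-\frac{d+2}{2v}\log t$, and in both cases the solution seen from there converges in law to a shift of one random travelling wave. The main tool is a boundary-weighted bound, uniform in time, on the two-point correlation function of the parabolic Anderson model in a half-space.

*Keywords:* Fisher–KPP equation; multiplicative noise; Bramson correction; two-point correlation; Dirichlet boundary condition.

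## 1. Introduction and main results

This paper concerns the invasion of the unstable state $u=0$ in the Itô equation

$$\partial_tu=\tfrac12\Delta u+b(u)+\sigma(u)\dot W,\qquad u(0,\cdot)=u_0,\qquad x=(x_1,x_\perp)\in\mathbb R^d,\quad d\ge3. \tag{1.1}$$

We work under three assumptions.

**Assumption 1.1.** The noise $\dot W$ on $\mathbb R\times\mathbb R^d$ is centered Gaussian with covariance $\delta(t-s)f(x-y)$. The function $f$ is nonnegative and nonnegative definite, and $f(x)\le C|x|^{-\beta}$ for some $\beta\in(0,2)$.

**Assumption 1.2.** On $[0,\infty)$, $b$ is locally Lipschitz and $\sigma$ is Lipschitz. For some $a>0$, $\lambda\in\mathbb R$, $\alpha\in(0,1]$ and $\gamma\ge2$,

$$|b(u)-au|+|\sigma(u)-\lambda u|\le C(u^{1+\alpha}+u^\gamma), \tag{1.2}$$

$$b(u)-b(u')\le a(u-u')\quad(u\ge u'\ge0),\qquad \limsup_{u\to\infty}b(u)/u<0. \tag{1.3}$$

**Assumption 1.3 (the $L^2$ region).** There is $\Lambda>0$ such that $|\sigma(u)|\le\Lambda u$ and, for a standard Brownian motion $B$ in $\mathbb R^d$,

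$$\Theta:=\mathbb E\exp\Big(\Lambda^2\int_0^\infty f(\sqrt2B_s)\,ds\Big)<\infty .$$

The initial function $u_0\ge0$ is bounded, nonrandom and not a.e. zero. It vanishes on $\mathbb H=\{x_1>0\}$ and is of one of two types:

- **(P)** $u_0$ depends only on $x_1$. We set $n=1$.
- **(L)** $u_0$ has compact support. We set $n=d$.

Put

$$v=\sqrt{2a},\qquad \nu=\frac{n+2}2,\qquad m(t)=vt-\frac\nu v\log t .$$

Without noise, the front is at $m(t)+O(1)$ and its profile converges to a travelling wave. This is due to Bramson [1] in case (P), and to Gärtner [8] and Roquejoffre, Rossi and Roussier-Michon [21] in case (L). Logarithmic delays are also known in periodic media [10, 15] and for branching random walks in an environment that is random in time only [16]. In a static random medium on the line, the front has fluctuations of order $\sqrt t$ [6]. Spreading speeds in space-time random flows were obtained in [20]. Wright–Fisher noise, which acts quite differently, is treated in [7, 17]. Equation (1.1) on a circle is studied in [11].

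For noise proportional to $u$ near zero, Tripathy, Rocco, Casademunt and van Saarloos [24] argued that the front fluctuates like a KPZ surface over $\mathbb R^d$, rather than over $\mathbb R^{d-1}$; see also [22, Section 7.3]. The KPZ equation has a weak coupling phase when $d\ge3$, so weak noise should leave the front flat. This is most striking for $d=3$, since an ordinary two-dimensional interface is expected to roughen at every noise level. We know of no earlier proof of this prediction. Nor do we know of an earlier result on the logarithmic delay or the limiting profile in a medium that is random in both space and time.

The tool comes from a paper of Candil, Chen and Lee [2], which deals with moments on bounded domains and not with fronts. Building on [4], they expand the two-point correlation function in iterated heat kernels. They control each term by the Brownian bridge identity and by an inequality that moves a boundary weight from one point to another. The outcome is a bound by the homogeneous solution, times a factor exponential in time, for all data that are integrable against the Dirichlet ground state.

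We show that in a half-space, under Assumption 1.3, the exponential factor can be removed. Following [9, 19], we regard the front as an absorbing wall for the linearized equation. The integral of the solution against the ground state $x_1$ then determines the shift of the front.

### 1.1 Main results

Let $S_{s,t}g$ be the solution at time $t$ started from $g$ at time $s$ (see Section 3.2). Put $\varphi(y)=(y^++1/v)e^{-vy^+}$, and let $U^T$ be the solution started at time $-T$ from $\varphi(x_1+vT)$. Assumptions 1.1–1.3 are in force in the three theorems below.

**Theorem 1.4 (Travelling wave).** *For each $t\in\mathbb R$, the limit $U(t,x)=\lim_{T\to\infty}U^T(t,x)$ exists in $L^1(\Omega)$, locally uniformly in $x$. Moreover:*

1. *$U(t)=S_{s,t}U(s)$ for $s<t$. The law of $U(t,vte_1+\cdot)$ does not depend on $t$ and is invariant under translations in $x_\perp$.*
2. *For every $x$, $U(0,x)>0$ a.s., and $U(0,x)$ is stochastically nonincreasing in $x_1$.*
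3. *$\mathbb EU(0,x)$ is bounded, and $|e^{vx_1}\mathbb EU(0,x)-x_1^+|\le C$.*

**Theorem 1.5 (Convergence to the wave).** *Let*

$$\mathcal D_t=\begin{cases}\displaystyle\int_{\mathbb R}(x_1-vt)^+e^{v(x_1-vt)}\,\mathbb Eu(t,x)\,dx_1&\text{in case (P)},\\[2mm] \displaystyle\int_{\mathbb R^d}(x_1-vt)^+e^{v(x_1-vt)}\,u(t,x)\,dx&\text{in case (L)}.\end{cases}$$

*Then $\mathcal D_t$ converges in $L^1(\Omega)$ to a limit $\mathcal D$, and $\mathcal D>0$ a.s. Put $c_n=2(2\pi)^{-n/2}$ and $\theta=v^{-1}\log(c_n\mathcal D)$. As $t\to\infty$,*

$$u(t,m(t)e_1+\cdot)\ \Longrightarrow\ U(0,\cdot-\theta e_1),$$

*where the copy of $U$ is independent of $\theta$. The convergence in law holds jointly for finitely many point values and finitely many integrals over half-lines $[z,\infty)\times\{x_\perp\}$.*

The shift $\theta$ is thus deterministic in case (P). In case (L) it is a functional of the environment, analogous to the Lalley–Sellke shift for branching Brownian motion [14].

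Both theorems rest on the next estimate. Let

$$h(x)=x_1^+,\qquad \Psi_t(x)=1\wedge\big(h(x)/\sqrt t\big),\qquad p_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}.$$

Let $\mathcal G_t$ be the Dirichlet heat kernel of $\frac12(\Delta_x+\Delta_{x'})+\Lambda^2f(x-x')$ on $\mathbb H\times\mathbb H$, defined by the Feynman–Kac formula.

**Theorem 1.6 (Two-point bound).** *For all $t>0$ and $x,x',z,z'\in\mathbb H$,*

$$\mathcal G_t(x,x';z,z')\le C\,\Psi_t(x)\Psi_t(x')\Psi_t(z)\Psi_t(z')\,p_{2t}(x-z)\,p_{2t}(x'-z').$$

**Remark 1.7.** For $\sigma(u)=\lambda u$, Assumption 1.3 says exactly that the associated polymer martingale is bounded in $L^2$. We expect Theorem 1.5 to extend further into the weak disorder phase (see [18] for that phase), but we do not prove this. Some restriction on the noise is necessary; see Remark 2.4.

### 1.2 Outline of the paper

Section 2 gives examples and deduces that the front is flat. Section 3 collects facts on heat kernels and solutions. Theorem 1.6 is proved in Section 4. Section 5 compares (1.1) with its linearization over one unit of time. Theorems 1.4 and 1.5 are proved in Sections 6 and 7.

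## 2. Examples and applications

**Example 2.1 (Coefficients).** Assumption 1.2 holds for $b(u)=au-u^2$ or $au-u^3$ with $\sigma(u)=\lambda u$. It also holds for $b(u)=au(1-u)$ with $\sigma(u)=\lambda u(1-u)^+$. In these models one can take $\Lambda=|\lambda|$ when $\lambda\neq0$.

**Example 2.2 (Noise).** If $\int f(x)|x|^{2-d}dx<\infty$, then $\Theta<\infty$ for small $\Lambda$, by Khasminskii's lemma.

For $d=3$ and $f(x)=e^{-|x|}$, it suffices that $2\Lambda$ be smaller than the first zero of the Bessel function $J_0$. Indeed, $\chi(r)=J_0(2\Lambda e^{-r/2})$ then lies between two positive constants. So does the radial function $r^{-1}\chi(r)\int_0^r\chi^{-2}$, which solves $\Delta\psi+\Lambda^2f\psi=0$. Itô's formula and Fatou's lemma give $\Theta<\infty$.

Define the position of the front above $x_\perp$ by

$$R(t,x_\perp)=\inf\Big\{r:\int_r^\infty u(t,x_1,x_\perp)\,dx_1\le1\Big\},$$

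and define $R_U(x_\perp)$ in the same way from $U(0,\cdot)$.

**Corollary 2.3 (Absence of roughening).** *The field $R_U$ is stationary and a.s. finite at each point, and $R(t,\cdot)-m(t)\Rightarrow R_U+\theta$ in finite-dimensional distributions. In case (P), the differences $R(t,x_\perp)-R(t,x_\perp')$ are tight as $t\to\infty$, uniformly in $x_\perp$ and $x_\perp'$.*

*Proof.* Let $I(r)=\int_r^\infty U(0,x_1,x_\perp)dx_1$. By Theorem 1.4, $I$ is a.s. finite and strictly decreasing, with limit $0$ at $+\infty$. Stochastic monotonicity and Markov's inequality give

$$\mathbb P\big(I(-K)<\delta K/2\big)\le2\,\mathbb P\big(U(0,0)<\delta\big).$$

Hence $I(-\infty)=\infty$ a.s., and $R_U(x_\perp)$ is the unique root of $I=1$. The convergence now follows from that of the half-line integrals in Theorem 1.5. In case (P), the law of $R(t,x_\perp)$ does not depend on $x_\perp$, which gives the last claim. ∎

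**Remark 2.4 (Strong noise).** Let $\sigma(u)=\lambda u$ and drop Assumption 1.3. Let $\mathcal W_t$ be the value at the origin of the parabolic Anderson model started from $1$. By comparison and the change of variables (3.5), $u(t,x)$ is stochastically dominated by $\|u_0\|_\infty e^{-v(x_1-vt)}\mathcal W_t$. Under very strong disorder $\mathcal W_t$ decays exponentially (see [13]), and the front then lags behind $vt$ by a multiple of $t$.

## 3. Preliminaries

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and $(\mathcal F_t)$ for the filtration of the noise. Constants $C$ and $c$ do not depend on time or space variables.

### 3.1 Heat kernel estimates

Let $P_t$ be the heat semigroup. Let $Q_t^\ell$ be the semigroup killed outside $\{x_1>\ell\}$, with $Q_t^\ell g=0$ on $\{x_1\le\ell\}$. The kernel of $Q_t=Q_t^0$ is

$$q_t(x,z)=p_t(x-z)\big(1-e^{-2x_1z_1/t}\big)\le 2x_1z_1t^{-1}p_t(x-z), \tag{3.1}$$

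and $Q_th=h$. We often use $p_s\le(t/s)^{d/2}p_t$ for $s\le t$, and $(1+|x|/\sqrt s)\,p_s(x)\le C_c\,p_{cs}(x)$ for $c>1$.

Put $k(t)=P_tf(0)$. Since $f$ is nonnegative definite, $k$ is nonincreasing and $P_tf\le k(t)$. Assumption 1.3 gives

$$\int_0^\infty k(t)\,dt<\infty. \tag{3.2}$$

Bold letters refer to pairs of particles: $\mathbf x=(x,x')$, $\mathbf p_t=p_t\otimes p_t$, $\mathbf q_t=q_t\otimes q_t$ and $\boldsymbol\Psi_t=\Psi_t\otimes\Psi_t$. We set $V(\mathbf x)=\Lambda^2f(x-x')$. Juxtaposed kernels are composed.

Parts (ii) and (iii) of the next lemma are versions of the estimates behind [2, Lemmas 7.1 and 5.1].

**Lemma 3.1.** *For $x,z\in\mathbb H$:*

- *(i) $q_t(x,z)\le C\Psi_t(x)p_{2t}(x-z)$.*
- *(ii) If $r\le t$, then $\Psi_r(x)\Psi_t(z)p_{2r}(x-z)\le C\Psi_t(x)p_{3r}(x-z)$.*
- *(iii) $\mathbf p_sV\mathbf p_t\le\Lambda^2k(s\wedge t)\,\mathbf p_{s+t}$ on the whole space.*
- *(iv) For every $c>0$, the function $\sum_{j\ge0}Q_j(e^{-cx_1})$ is bounded.*

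*Proof.* (i) If $x_1\ge\sqrt t$, use $q_t\le p_t$. Otherwise use (3.1) and $x_1z_1/t\le\Psi_t(x)(1+|x-z|/\sqrt t)$.

(ii) We have $\Psi_t(z)\le\Psi_t(x)+|x-z|/\sqrt t$ and $\sqrt{r/t}\,\Psi_r(x)\le\Psi_t(x)$. Hence $\Psi_r(x)\Psi_t(z)\le\Psi_t(x)(1+|x-z|/\sqrt r)$.

(iii) The bridge identity reads $p_s(x-\xi)p_t(\xi-z)=p_{s+t}(x-z)\,p_\tau(\xi-\bar\xi)$, where $\tau=st/(s+t)$ and $\bar\xi=(tx+sz)/(s+t)$. Apply it to both particles. The remaining integral of $f$ is at most $k(2\tau)\le k(s\wedge t)$.

(iv) By (3.1), the one-dimensional kernel satisfies

$$\sum_{j\ge1}q_j(y,\xi)\le \frac{Cy\xi}{1+|y-\xi|}\le C(1+\xi)^2.\qquad∎$$

**Lemma 3.2.** *Let $D\ge0$ be continuous for times in $(s,t]$, with $D(r)\le P_{r-r'}D(r')<\infty$ for $s\le r'<r\le t$. If $D\le\eta$ on $\{x_1=\ell\}$, then*

$$D(t)\le Q^\ell_{t-s}D(s)+\eta\,(1-Q^\ell_{t-s}1)\qquad\text{on }\{x_1>\ell\}.$$

*Proof.* Stop the submartingale $D(t-r,x+B_r)$, $0\le r\le t-s$, when $x+B_r$ reaches $\{x_1=\ell\}$. ∎

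### 3.2 Mild solutions

Consider $\mathcal F_s$-measurable data $g\ge0$ with $\sup_x\|g(x)\|_p<\infty$ for all $p$. For Lipschitz $b$ and $\sigma$ vanishing at $0$, we use the following standard facts [3, 5, 12].

- There is a unique mild solution whose moments are bounded on bounded time intervals.
- It is nonnegative, $L^p(\Omega)$-continuous after time $s$, and has the flow property.
- It is nondecreasing in the data and in the drift.
- For linear coefficients and data not a.e. zero, it is a.s. positive at every later point.

For $b$ as in Assumption 1.2, the Lipschitz drifts $b_j(u)=\int_0^u\max(b',-j)$ decrease to $b$. We define $S_{s,t}g$ as the decreasing limit of the corresponding solutions. It is nondecreasing in $g$. By (1.2) and dominated convergence it is a mild solution: for $s=0$,

$$\begin{aligned}u(t,x)={}&e^{at}P_tg(x)+\int_0^te^{a(t-r)}P_{t-r}[b(u)-au](r,x)\,dr\\&+\int_0^t\!\!\int e^{a(t-r)}p_{t-r}(x-z)\,\sigma(u(r,z))\,W(dr,dz).\end{aligned} \tag{3.3}$$

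**Lemma 3.3.** *We have*

$$\mathbb E(S_{s,t}g-S_{s,t}g')^+\le e^{a(t-s)}P_{t-s}\,\mathbb E(g-g')^+. \tag{3.4}$$

*There is $M_0$ such that $\mathbb ES_{s,t}g\le\max(M_0,\sup\mathbb Eg)$ for all $t\ge s$.*

*Proof.* For $g\ge g'$, take expectations in the mild equations and use (1.3). In general, replace $g$ by $g\vee g'$. For the last claim, use $b(u)\le c(M_0-u)$, which holds for suitable $c,M_0>0$. ∎

Since (3.4) holds uniformly for the drifts $b_j$, the flow property passes to $S$. Inequality (3.4) also extends $S$ by continuity to all data with $\sup\mathbb Eg<\infty$, and Theorem 1.4(1) is meant in this sense. Put $M=\max(M_0,\|u_0\|_\infty,1/v)$.

### 3.3 The moving frame

To a solution $u$ we associate

$$w(t,x)=e^{vx_1}u(t,x+vte_1). \tag{3.5}$$

The sheared noise $\dot W(t,x+vte_1)$ has the same law as $\dot W$. Because $a=v^2/2$, the change of variables turns $e^{at}P_t$ into $P_t$. So the flow $\hat S$ of $w$ satisfies

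$$\mathbb E(\hat S_{s,t}g-\hat S_{s,t}g')^+\le P_{t-s}\,\mathbb E(g-g')^+. \tag{3.6}$$

In particular, Lemma 3.2 applies to $\mathbb Ew$, and to $\mathbb E|w-w'|$ for any two solutions.

Let $Z_{s,t}$ be the flow of $\partial_tw=\frac12\Delta w+\lambda w\dot W$ with the sheared noise. Let $Z^\ell_{s,t}$ be the flow of the same equation in $\{x_1>\ell\}$ with Dirichlet condition, extended by zero. These are $L^2$ limits of Feynman–Kac formulas with mollified noise. Therefore, for $g\ge0$ and $\ell'\le\ell$,

$$0\le Z^\ell_{s,t}g\le Z^{\ell'}_{s,t}g\le Z_{s,t}g,\qquad \mathbb EZ^\ell_{s,t}g=Q^\ell_{t-s}\mathbb Eg,\qquad \mathbb EZ_{s,t}g=P_{t-s}\mathbb Eg. \tag{3.7}$$

Iterating the Itô isometry as in [2, Proposition 6.2], and using $|\lambda|\le\Lambda$, gives

$$\mathbb E\big[Z^0_{s,t}g(x)\,Z^0_{s,t}g(x')\big]\le\int\mathcal G_{t-s}(\mathbf x,\mathbf z)\,\mathbb E[g(z)g(z')]\,d\mathbf z \tag{3.8}$$

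whenever the two-point function of $g$ is nonnegative.

## 4. The two-point correlation function

### 4.1 The whole space

Let $\overline{\mathcal G}_t\ge\mathcal G_t$ be the kernel of the same operator on $\mathbb R^d\times\mathbb R^d$. Bounds like the next one underlie the local limit theorem for directed polymers [23, 25]. We include a proof for our class of $f$.

**Lemma 4.1.** *For all $t>0$, $\overline{\mathcal G}_t\le C\,\mathbf p_t$.*

*Proof.* The ratio $\overline{\mathcal G}_t/\mathbf p_t$ equals $\mathbb E\exp(\Lambda^2\int_0^tf(\sqrt2X_s+l(s))\,ds)$, where $X$ is a Brownian bridge from $0$ to $0$ and $l$ is affine. Writing $f$ as the Fourier transform of a positive measure shows that each moment of the integral is largest when $l=0$. Let $J(t)$ be the ratio for $l=0$.

The function $J$ is locally bounded. Indeed, by Lemma 3.1(iii), each term of its series is bounded by the preceding one integrated against $\Lambda^2(k(s)+k(t-s))\,ds$. Since $k$ is nonincreasing,

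$$\int_0^t\big(k(s)+k(t-s)\big)e^{-\mu(t-s)}ds\le2\int_0^\infty k(s)e^{-\mu s}ds\longrightarrow0\quad(\mu\to\infty). \tag{4.1}$$

So $J(t)\le2e^{\mu t}$ for large $\mu$.

Let $\Gamma_t$ be the heat kernel of $\Delta+\Lambda^2f$ on $\mathbb R^d$. Then $J(t)=\Gamma_t(0,0)/p_{2t}(0)$, and

$$\int\Gamma_r(0,z)\,dz\le\Theta,\qquad \Lambda^2\int_0^\infty\!\!\int\Gamma_r(0,z)f(z)\,dz\,dr=\Theta-1 .$$

Apply $e^I\le1+Ie^I$ to the part of the Feynman–Kac exponent that comes from $[t/4,t/2]$. This gives

$$\Gamma_t(0,0)\le(\Gamma_{t/4}\,p_{t/2}\,\Gamma_{t/2})(0,0)+\Lambda^2\int_{t/4}^{t/2}(\Gamma_r\,f\,\Gamma_{t-r})(0,0)\,dr .$$

The first term is at most $\Theta^2p_{t/2}(0)$. In the second, $\Gamma_{t-r}\le J(t-r)\,p_t(0)$. Hence

$$J(t)\le2^d\Theta^2+o(1)\sup_{s\le t}J(s)\qquad(t\to\infty),$$

and $J$ is bounded. ∎

### 4.2 Proof of Theorem 1.6

We first obtain the boundary weight at one end. Set

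$$A(t)=\sup_{\mathbf x,\mathbf z}\frac{\mathcal G_t(\mathbf x,\mathbf z)}{\boldsymbol\Psi_t(\mathbf x)\,\mathbf p_{2t}(\mathbf x-\mathbf z)} .$$

Replace $V$ for the moment by $V\wedge j$. Then $\mathcal G_t\le e^{jt}\mathbf q_t$, so $A$ is locally bounded by Lemma 3.1(i). The constants below do not depend on $j$.

Use Lemma 4.1 on the second half of the time interval and Duhamel's formula on the first half:

$$\mathcal G_t\le C\,\mathcal G_{t/2}\,\mathbf p_{t/2}\le C\,\mathbf q_{t/2}\mathbf p_{t/2}+C\int_0^{t/2}\mathcal G_rV\mathbf q_{t/2-r}\mathbf p_{t/2}\,dr .$$

By Lemma 3.1(i), the first term is at most $C\boldsymbol\Psi_t(\mathbf x)\,\mathbf p_{3t/2}$.

Let $r\le t/4$. Lemma 3.1(i) gives

$$(q_{t/2-r}\,p_{t/2})(\xi,z)\le C\Psi_t(\xi)\,p_{3t/2-2r}(\xi-z).$$

Lemma 3.1(ii) moves the weight $\Psi_t$ from the intermediate point $\xi$ to $x$. By Lemma 3.1(iii), the integrand is then at most

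$$CA(r)\,\boldsymbol\Psi_t(\mathbf x)\,\mathbf p_{3r}V\mathbf p_{3t/2-2r}\le CA(r)k(r)\,\boldsymbol\Psi_t(\mathbf x)\,\mathbf p_{3t/2+r}.$$

For $t/4<r\le t/2$, use $\Psi_r\le2\Psi_t$ and $q\le p$. The integrand is at most

$$CA(r)\,\boldsymbol\Psi_t(\mathbf x)\,\mathbf p_{2r}V\mathbf p_{t-r}\le CA(r)k(r)\,\boldsymbol\Psi_t(\mathbf x)\,\mathbf p_{t+r}.$$

All the resulting Gaussian kernels are at most $C\mathbf p_{2t}$. Therefore

$$A(t)\le C+C\int_0^tk(r)A(r)\,dr .$$

By Gronwall's lemma and (3.2), $A$ is bounded. Let $j\to\infty$. The theorem follows from the symmetry of $\mathcal G$ and from $\mathcal G_t=\mathcal G_{t/2}\mathcal G_{t/2}$. ∎

**Corollary 4.2.** *For $\mathcal F_s$-measurable $g\ge0$ and all $t>0$,*

$$\|Z^0_{s,s+t}g\|_2\le C\,\Psi_t\,P_{2t}(\Psi_t\|g\|_2), \tag{4.2}$$

$$\|Z^0_{s,s+t}h\|_2\le Ch,\qquad \Big\|\int h\,Z^0_{s,s+t}g\,dx\Big\|_2\le C\int h\,\|g\|_2\,dx. \tag{4.3}$$

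*If $g$ is nonrandom and $e^{-vx_1}g$ is bounded, then*

$$\|\hat S_{0,t}g\|_2\le CP_tg. \tag{4.4}$$

*Proof.* The bounds (4.2) and (4.3) follow from (3.8), Theorem 1.6 and $\Psi_tP_{2t}h\le3h$.

For (4.4), the drift term in (3.3) is nonpositive and $u\ge0$. Hence the two-point function $\rho_t$ of $\hat S_{0,t}g$ satisfies

$$\rho_t\le\mathbf p_t(g\otimes g)+\int_0^t\mathbf p_{t-r}V\rho_r\,dr .$$

Iteration gives $\rho_t\le\overline{\mathcal G}_t(g\otimes g)$, and Lemma 4.1 applies. ∎

## 5. Linearization at the unstable state

In this section $0<\tau\le1$, all flows run from $s$ to $s+\tau$, and all data are nonnegative and $\mathcal F_s$-measurable. Put

$$\mathcal R[g]=\mathbb E\big[g\,(1\wedge e^{-vx_1}g)^\alpha\big]\le\min\big(\mathbb Eg,\ e^{-\alpha vx_1}\|g\|_2^{1+\alpha}\big). \tag{5.1}$$

**Lemma 5.1.** $\mathbb E|\hat Sg-Zg|\le CP_\tau\mathcal R[g]$.

*Proof.* Undo (3.5), condition on $\mathcal F_s$ and take $s=0$. Let $u$ and $\bar u$ start from the same nonrandom $g_0$, where $\bar u$ has the linear coefficients $au$ and $\lambda u$. We must show that

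$$\mathbb E|u(\tau)-\bar u(\tau)|\le CP_\tau\big[g_0(1\wedge g_0)^\alpha\big].$$

By (3.4), replacing $g_0$ by $g_0\wedge1$ costs at most $2e^aP_\tau(g_0-1)^+$. So we may assume $g_0\le1$.

For $\psi\ge0$ define

$$\mathcal I[\psi](t,x)^2=\int_0^t\!\!\iint p_{t-r}(x-z)\,p_{t-r}(x-z')\,f(z-z')\,\psi(r,z)\psi(r,z')\,dz\,dz'\,dr .$$

The map $\mathcal I$ is monotone and subadditive. By Lemma 3.1(iii) and (4.1), for every $G\ge0$,

$$\mathcal I[e^{\mu\cdot}P_\cdot G](t)\le\eta_\mu\,e^{\mu t}P_tG,\qquad \eta_\mu\to0\ \text{ as }\mu\to\infty .$$

Choose $\mu$ with $K\eta_\mu\le\frac12$ and iterate, bounding the remainder by the case $G=1$. For bounded $\psi$ on $[0,1]\times\mathbb R^d$ we obtain

$$\psi\le KP_\cdot G+K\mathcal I[\psi]\quad\Longrightarrow\quad\psi\le C_KP_\cdot G. \tag{5.2}$$

Drop the nonpositive drift term in (3.3) and apply Burkholder's inequality. Then (5.2) gives $\|u(t)\|_p\le C_pP_tg_0$ for $t\le1$. By (1.2), $g_0\le1$ and Jensen's inequality,

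$$\|b(u)-au\|_2+\|\sigma(u)-\lambda u\|_2\le C(P_tg_0)^{1+\alpha}\le CP_t(g_0^{1+\alpha}).$$

Now subtract the equations for $u$ and $\bar u$, and apply (5.2) with $\psi=\|u-\bar u\|_2$ and $G=g_0^{1+\alpha}$. ∎

**Corollary 5.2.** *If $g_0\ge0$ is not a.e. zero, then $S_{s,t}g_0(x)>0$ a.s. for each $t>s$ and each $x$.*

*Proof.* We may assume $g_0\le1$ and, by iteration, $t-s\le1$. For $\delta\le1$ we have $Sg_0\ge S(\delta g_0)$. By Lemma 5.1, $\delta^{-1}S(\delta g_0)(x)$ converges in $L^1$, as $\delta\to0$, to the solution of the linear equation, which is positive. ∎

We now add the wall. Put

$$e_\tau[g]=CP_\tau\mathcal R[g]+(P_\tau-Q_\tau)\mathbb Eg,$$

so that $\mathbb E|\hat Sg-Z^0g|\le e_\tau[g]$ by Lemma 5.1 and (3.7).

**Lemma 5.3.** *For any two data $g$ and $\tilde g$,*

$$\mathbb E|\hat Sg-Z^0\tilde g|\le Q_\tau\mathbb E|g-\tilde g|+e_\tau[g], \tag{5.3}$$

$$\mathbb E(Z^0\tilde g-\hat Sg)^+\le Q_\tau\mathbb E(\tilde g-g)^++e_\tau[\tilde g], \tag{5.4}$$

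$$\mathbb E(\hat Sg-Z^0\tilde g)^+\le Q_\tau\mathbb E(g-\tilde g)^++e_\tau[\tilde g]+(P_\tau-Q_\tau)\mathbb Eg. \tag{5.5}$$

*Proof.* For (5.3), insert $Z^0g$. For (5.5), insert $\hat S\tilde g$ and use (3.6), together with

$$P_\tau\mathbb E(g-\tilde g)^+\le Q_\tau\mathbb E(g-\tilde g)^++(P_\tau-Q_\tau)\mathbb Eg .$$

For (5.4), first use $Z^0\tilde g\le Z\tilde g$. Then insert $\hat S\tilde g$, and apply Lemma 5.1, (3.6) and the last display with $g$ and $\tilde g$ exchanged. ∎

## 6. The travelling wave

Let $w^T$ correspond to $U^T$ under (3.5). Then $w^T(-T,x)=e^{vx_1}\varphi(x_1)$, which differs from $h$ by at most $1/v$.

**Lemma 6.1.** *For all $T$, all $t\ge-T$ and all $x$, we have $\mathbb E|w^T(t,x)-Z^0_{-T,t}h(x)|\le C$.*

*Proof.* Call the left side $D(t,x)$. Outside $\mathbb H$, we have $D=\mathbb Ew^T\le Me^{vx_1}\le M$.

Let $\tilde w=Z^0_{-T,\cdot}h$. Then $\mathbb E\tilde w=h\le e^{vx_1}/v$, and $\mathcal R[\tilde w]\le Ch^{1+\alpha}e^{-\alpha vx_1}$ by (4.3). Also $(P_\tau-Q_\tau)e^{vx_1}\le Ce^{-x_1}$ on $\mathbb H$, because the probability of reaching the wall in unit time has a Gaussian tail. Adding (5.4) and (5.5) gives

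$$D(r+\tau)\le Q_\tau D(r)+Ce^{-cx_1}\qquad\text{on }\mathbb H,\quad 0<\tau\le1.$$

Iterate with unit steps and one final shorter step, and apply Lemma 3.1(iv). ∎

### 6.1 Proof of Theorem 1.4

By stationarity of the noise, it suffices to prove convergence at $t=0$.

Fix $T_0>0$. Since $Q_th=h$, the process $T\mapsto Z^0_{-T,-T_0}h(x)$ is a martingale with respect to the noise on $[-T,-T_0]$. It converges in $L^2$ by (4.3). Let $D=\mathbb E|w^T-w^{T'}|$. By Lemma 6.1,

$$D(-T_0)\le C+\delta_{T,T'},$$

where $0\le\delta_{T,T'}\le2h$ and $\delta_{T,T'}\to0$ pointwise as $T,T'\to\infty$.

We also have $D\le2Me^{vx_1}$. Lemma 3.2 with $\ell=-K$ and dominated convergence give, locally uniformly on $\{x_1>-K\}$,

$$\limsup_{T,T'\to\infty}D(0,x)\le2Me^{-vK}+C\,Q^{-K}_{T_0}1(x).$$

Let $T_0\to\infty$ and then $K\to\infty$. This proves the convergence.

Part (1) follows from (3.4) and the invariance of the sheared noise. Part (3) follows from Lemmas 3.3 and 6.1. Since $\varphi$ is nonincreasing, comparison and translation invariance give the stochastic monotonicity.

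Finally, the noise is mixing under translations in $x_\perp$, because $f$ vanishes at infinity. The event that $U(-1,\cdot)$ vanishes a.e. is invariant under these translations. By part (3) its probability is less than one, so it is zero. Corollary 5.2 now gives $U(0,x)>0$ a.s. ∎

## 7. The leading edge and convergence to the wave

Let $w$ correspond to the solution of (1.1). To treat cases (P) and (L) together, we use the following notation.

- $\int^*$ denotes integration over $x_1,\dots,x_n$, and $p^{(n)}_t(x)$ is the heat kernel in these variables.
- $\mathcal N(g)=\int^*h\,\mathbb E|g|$.
- $\mathcal A(g)=\int hg\,dx$ in case (L), and $\mathcal A(g)=\int^*h\,\mathbb Eg$ in case (P).

In case (P), all random fields below are stationary in $x_\perp$. The norm $\mathcal N$ is the half-space analogue of the ground state norm in [2].

We have $\mathcal D_t=\mathcal A(w(t))$ and $\mathbb E|\mathcal A(g)|\le\mathcal N(g)$. Both $Q_t$ and $Z^0$ are contractions for $\mathcal N$. With $\omega(x)=e^{-x_1^2/2}$, we have $0\le P_\tau h-h\le\omega$ for $\tau\le1$, and therefore

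$$\mathcal N(e_\tau[g])\le C\int^*h\,\mathcal R[g]+C\int^*\omega\,\mathbb Eg. \tag{7.1}$$

### 7.1 The amplitude

Let $F(t,x_1)$ be the integral of $\mathbb Ew(t,x)$ over $x_2,\dots,x_n$. For $n=1$ this is just $\mathbb Ew$.

**Lemma 7.1.** *For $t\ge1$, we have $\|w(t)\|_2\le Cp^{(n)}_{2t}$ on $\mathbb H$, and*

$$F(t,y)\le C(1+|y|)\,t^{-3/2}\log^2(2t)\,e^{-(y^+)^2/2t}\qquad(y\in\mathbb R). \tag{7.2}$$

*Proof.* The first bound follows from (4.4).

We have $\mathbb Eu(r)\le M\wedge e^{ar}P_ru_0$. In case (L), use the first of these bounds for $|x_\perp|\le C(1+r)$ and the second elsewhere. In both cases we get $F(r,y)\le C(1+r)^de^{vy}$.

Put $L=(d+2)v^{-1}\log(2t)$. Then $F(r,y)\le Ct^{-2}$ for $r\le t$ and $y\le-L$. For $y>-L$, apply Lemma 3.2 in one dimension with $\ell=-L$. Since $F(0,y)\le Ce^{vy}\mathbf 1_{y\le0}$, (3.1) gives

$$F(t,y)\le C\big(L(y+L)t^{-3/2}+t^{-2}\big)e^{-(y^+)^2/2t}.\qquad∎$$

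**Proposition 7.2.** *For $t\ge s\ge1$,*

$$\mathcal N\big(w(t)-Z^0_{s,t}w(s)\big)\le Cs^{-1/3}. \tag{7.3}$$

*Moreover, $\mathcal D_t$ converges in $L^1$ to a limit $\mathcal D$, and $\mathcal D>0$ a.s.*

*Proof.* **Step 1: convergence.** Let $r\ge1$, and split $\int^*h\,\mathcal R[w(r)]$ at $x_1=3\log(2r)/(\alpha v)$. Below this level, the first bound in (5.1) and (7.2) give $Cr^{-3/2}\log^5(2r)$. Above it, the second bound in (5.1) and Lemma 7.1 give $Cr^{-2}$. By (7.1) and (7.2),

$$\mathcal N(e_\tau[w(r)])\le Cr^{-4/3}.$$

Summing (5.3) over $r=s,s+1,\dots$ proves (7.3).

In case (P), $\mathcal A(Z^0_{s,t}w(s))$ is constant in $t$. In case (L) it is a martingale, bounded in $L^2$ by (4.3). Together with (7.3), this shows that $\mathcal D_t$ is Cauchy in $L^1$.

**Step 2: positivity.** Fix $s,L\ge1$ and $\delta\in(0,1)$. Let

$$E=[L,L+1]\times[0,1]^{n-1}\times\mathbb R^{d-n},\qquad g=(w(s)\wedge\delta)\mathbf 1_E,\qquad \tilde w_j=Z^0_{s,s+j}g .$$

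By (4.2), $\|\tilde w_j\|_2\le C\delta$, and $\|\tilde w_j\|_2\le C_L\,\delta\,j^{-1}h\,p^{(n)}_{3j}$ for $j\ge1$. Hence

$$\sum_{j\ge0}\int^*h\,\mathcal R[\tilde w_j]\le C_L\delta^{1+\alpha}.$$

By Lemma 3.1(iv), $\sum_j\int^*\omega\,\mathbb E\tilde w_j\le C\delta$. Since $g\le w(s)$, summing (5.4) and using (7.1) gives

$$\mathcal N\big((\tilde w_j-w(s+j))^+\big)\le C_0\delta+C_L\delta^{1+\alpha}, \tag{7.4}$$

where $C_0\ge1$ does not depend on $L$, $s$ or $\delta$. Take $L=2C_0$. By Corollary 5.2, $g/\delta\to\mathbf 1_E$ a.e. as $\delta\to0$.

In case (P), (7.4) gives $\mathcal D\ge\mathcal A(g)-C_0\delta-C_L\delta^{1+\alpha}$. This is positive for small $\delta$.

In case (L), the same estimates hold conditionally on $\mathcal F_s$. The martingale $\mathcal A(\tilde w_j)$ has a limit $\tilde{\mathcal D}$, and by (4.3),

$$\mathbb E[\tilde{\mathcal D}\mid\mathcal F_s]\ge L\int g\,dx,\qquad \mathbb E[\tilde{\mathcal D}^2\mid\mathcal F_s]\le CL^2\delta^2 .$$

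The Cauchy–Schwarz inequality, (7.4) and Fatou's lemma give

$$CL\delta\,\mathbb P(\mathcal D>0\mid\mathcal F_s)^{1/2}\ge\mathbb E[\tilde{\mathcal D}\mathbf 1_{\mathcal D>0}\mid\mathcal F_s]\ge L\int g\,dx-C_0\delta-C_L\delta^{1+\alpha}.$$

Divide by $\delta$ and let $\delta\to0$. We get $\mathbb P(\mathcal D>0\mid\mathcal F_s)\ge c>0$, with $c$ independent of $s$. Lévy's zero–one law shows that $\mathcal D>0$ a.s. ∎

### 7.2 Loss of memory

The next result says that, on the diffusive scale, the remote past acts only through $\mathcal D$. Put

$$\kappa_t=2t^{-1}h\,p^{(n)}_t,$$

so that $\int^*h\kappa_t=1$ and $Q_s\kappa_t=\kappa_{s+t}$. For fixed $\varepsilon\in(0,1/4]$, set

$$T=\varepsilon t,\qquad t_0=t-2T,\qquad t_1=t-T,\qquad \mathcal D'=(\mathcal D_{t_0}\vee t^{-1})\wedge t .$$

Then $\mathcal D'$ is $\mathcal F_{t_0}$-measurable and converges to $\mathcal D$ in $L^1$ as $t\to\infty$.

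**Proposition 7.3.** *As $t\to\infty$, $\ \mathcal N\big(w(t_1)-Z^0_{t_0,t_1}(\mathcal D'\kappa_{t_0})\big)\to0$.*

*Proof.* Fix $s\ge1$ and $N\ge2s$, and let $\tilde w(r)=Z^0_{s,r}w(s)$. For $t_0>N$ write

$$\tilde w(t_0)=Q_{t_0-N}\tilde w(N)+\zeta,$$

where $\zeta$ is the stochastic integral over $[N,t_0]$.

**Step 1: the noise on $[N,t_0]$ is negligible.** Let $\rho_r$ be the two-point function of $\tilde w(r)$. By (4.2) and Lemma 7.1, for $r\ge N$,

$$\rho_r(\boldsymbol\xi)\le C_s\,r^{-1}p^{(n)}_{3r}(\xi)\,p^{(n)}_{3r}(\xi').$$

The two-point function of $\zeta$ is nonnegative and at most $\int_N^{t_0}\mathbf q_{t_0-r}V\rho_r\,dr$. By (3.8) and $\mathbf q\le\mathcal G$,

$$\|Z^0_{t_0,t_1}\zeta(x)\|_2^2\le\int_N^{t_0}\!\!\int\mathcal G_{t_1-r}(x,x;\boldsymbol\xi)\,V(\boldsymbol\xi)\,\rho_r(\boldsymbol\xi)\,d\boldsymbol\xi\,dr .$$

Apply Theorem 1.6 with $\Psi_{t_1-r}(\xi)\le\xi_1/\sqrt T$, and use $\xi_1r^{-1/2}p^{(n)}_{3r}(\xi)\le Cp^{(n)}_{4r}(\xi)$. Each particle then contributes at most

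$$C_sT^{-1/2}\,p^{(n)}_{4r}(\xi)\,p_{2(t_1-r)}(x-\xi)=C_sT^{-1/2}\,p^{(n)}_{2t_1+2r}(x)\,\pi(\xi).$$

By the bridge identity, $\pi$ is a Gaussian density on $\mathbb R^d$ with covariance at least $2\varepsilon r$ times the identity. Hence $\iint f(\xi-\xi')\pi(\xi)\pi(\xi')\le k(4\varepsilon r)$. Since $p^{(n)}_{2t_1+2r}\le Cp^{(n)}_{4t}$ and $\int^*h\,p^{(n)}_{4t}=C\sqrt t$, we obtain

$$\mathcal N(Z^0_{t_0,t_1}\zeta)\le C_{s,\varepsilon}\Big(\int_N^\infty k(4\varepsilon r)\,dr\Big)^{1/2}. \tag{7.5}$$

**Step 2: the heat flow keeps only the amplitude.** We claim that, for $g=\tilde w(N)$,

$$\mathcal N\big(Q_{t_0-N}g-\mathcal A(g)\kappa_{t_0}\big)\to0\qquad(t\to\infty). \tag{7.6}$$

In case (L), consider for $z\in\mathbb H$ the integral

$$\int h(x)\,\big|q_{t_0-N}(x,z)-h(z)\kappa_{t_0}(x)\big|\,dx .$$

It is at most $2h(z)$, and it tends to $0$ by Brownian scaling and Scheffé's lemma. Dominated convergence gives (7.6).

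In case (P), the same argument in the first coordinate replaces $Q_{t_0-N}g$ by $\kappa_{t_0}P_{t_0-N}G$, where $G(x_\perp)=\int hg\,dx_1$. The field $G$ is stationary, ergodic and integrable. By the mean ergodic theorem, $\mathbb E|P_{t_0-N}G-\mathbb EG|\to0$, which again gives (7.6).

**Step 3: conclusion.** By (7.3), $\mathbb E|\mathcal A(\tilde w(N))-\mathcal D_N|\le Cs^{-1/3}$. Combining (7.3), (7.5) and (7.6), the upper limit of the quantity in the statement is at most

$$Cs^{-1/3}+\mathbb E|\mathcal D_N-\mathcal D|+C_{s,\varepsilon}\Big(\int_N^\infty k(4\varepsilon r)\,dr\Big)^{1/2}.$$

Let $N\to\infty$, using (3.2), and then let $s\to\infty$. ∎

### 7.3 Proof of Theorem 1.5

The assertions on $\mathcal D$ are contained in Proposition 7.2. We compare $u$ with a shifted approximation of the wave. Put

$$c_t=c_n\mathcal D't^{-\nu},\qquad y_t=v^{-1}\log c_t,\qquad \theta_t=v^{-1}\log(c_n\mathcal D').$$

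Then $|y_t|\le C\log t$, and $\theta_t\to\theta$ in probability.

Let $u'$ be the solution started at time $t_0$ from $\varphi(x_1-vt_0-y_t)$, and let $w'$ be its transform (3.5). Conditionally on $\mathcal F_{t_0}$, the field $u'(t,m(t)e_1+\cdot)$ has the law of $U^{2T}(0,\cdot-\theta_te_1)$. By Lemma 6.1, $\mathbb EU^{2T}(0,x)\le(C+x_1^+)e^{-vx_1}$. Theorem 1.4 and dominated convergence therefore show that $u'$ has the limit claimed in Theorem 1.5, for point values and half-line integrals alike. It remains to compare $u$ with $u'$.

Fix $K>0$, and put $\ell=-\frac\nu v\log t-K$ and $h_\ell(x)=(x_1-\ell)^+$. Let $D=\mathbb E|w-w'|$, so that $D\le2Me^{vx_1}$. Lemma 3.2 gives, on $\{x_1>\ell\}$,

$$D(t)\le2Me^{-vK}t^{-\nu}+Q^\ell_T(D_1+D_2+D_3), \tag{7.7}$$

where

$$\begin{aligned}D_1&=\mathbb E\big|w(t_1)-Z^0_{t_0,t_1}(\mathcal D'\kappa_{t_0})\big|,\\ D_2&=\mathbb E\big|Z^0_{t_0,t_1}(\mathcal D'\kappa_{t_0}-c_th)\big|,\\ D_3&=\mathbb E\big|c_tZ^0_{t_0,t_1}h-w'(t_1)\big|.\end{aligned}$$

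*The term $D_1$.* By Proposition 7.3 and (7.2),

$$\int^*h_\ell D_1\le\mathcal N(D_1)+|\ell|\int_\ell^\infty F(t_1,y)\,dy+|\ell|\,\mathbb E\mathcal D'\int^*\kappa_{t_1}\longrightarrow0 .$$

By (3.1),

$$Q^\ell_TD_1\le Ch_\ell\,T^{-\nu}\int^*h_\ell D_1=o(1)\,t^{-\nu}h_\ell .$$

*The term $D_2$.* We have $|\kappa_{t_0}-c_nt^{-\nu}h|\le Ct^{-\nu}h_\ell\,(\varepsilon+|x|^2/t)$ and $Q_T\le Q_T^\ell$. The $h_\ell$-transform of $Q^\ell$ makes $x_1-\ell$ a three-dimensional Bessel process and leaves $x_\perp$ Brownian. Hence

$$Q^\ell_TD_2(x)\le Ct^{-\nu}h_\ell(x)\Big(\varepsilon+\frac{|x|^2+\ell^2}t\Big).$$

*The term $D_3$.* Condition on $\mathcal F_{t_0}$. By Lemma 6.1, the $L^1$ distance between $w'(t_1,x)$ and $c_tZ^{y_t}_{t_0,t_1}h_{y_t}(x)$ is at most $Cc_t$. By (3.7), the difference $Z^{y_t}_{t_0,t_1}h_{y_t}-Z^0_{t_0,t_1}h$ has constant sign, and its mean $h_{y_t}-h$ is bounded by $|y_t|$. So $D_3\le Ct^{-\nu}\log t$. Since $Q^\ell_T1\le h_\ell/\sqrt T$,

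$$Q_T^\ell D_3=o(1)\,t^{-\nu}h_\ell .$$

Evaluate (7.7) at $x_1=z-\frac\nu v\log t$ and multiply by $e^{-vx_1}=t^\nu e^{-vz}$. For all $z>-K$ and all $x_\perp$,

$$\mathbb E|u-u'|\big(t,m(t)+z,x_\perp\big)\le e^{-vz}\Big\{2Me^{-vK}+C(z+K)\Big(\varepsilon+\frac{z^2+|x_\perp|^2}t+o(1)\Big)\Big\}.$$

Here $C$ does not depend on $\varepsilon$ or $K$, and $o(1)$ does not depend on $(z,x_\perp)$.

Let $t\to\infty$, then $\varepsilon\to0$, then $K\to\infty$. The right side tends to zero at each point, and also after integration over any half-line $[z_0,\infty)$. Since the limit in law of $u'$ does not depend on $\varepsilon$, the theorem follows. ∎
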